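# Non-uniqueness at the uniqueness threshold for percolation on hyperbolic groups and rank-one lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Bernoulli percolation does not have a unique infinite cluster at $p_u$ on any Cayley graph of a group whose Floyd boundary is infinite and cannot be disconnected by two points. This covers all lattices in real hyperbolic space of dimension at least three and in complex hyperbolic space of complex dimension at least two. We disprove one direction of a conjecture of Hutchcroft and Pan, and prove the other direction for torsion-free hyperbolic groups. On hyperbolic groups, we also show that the growth rate of the clusters jumps at $p_u$ exactly when uniqueness fails there.

## 1. Introduction

Consider Bernoulli bond percolation on a Cayley graph $G$ with identity $o$. Write $K_x$ for the cluster of $x$ and $\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y)$. Let $p_u$ be the infimum of the $p$ for which there is a unique infinite cluster. Whether uniqueness holds *at* $p_u$ has been a basic problem since Benjamini and Schramm introduced this threshold [BS96].

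### Previous results

Uniqueness at $p_u$ holds for infinitely-ended groups, where $p_u=1$, and for nonamenable planar Cayley graphs [BS01a]. It fails for:

- nonamenable products [Sc, Pe];
- Kazhdan groups [LS];
- nonamenable groups generated by two commuting infinite finitely generated subgroups, and related groups [GT];
- groups with an amenable $wq$-normal subgroup of exponential growth [HP1].

The non-uniqueness proofs use commutation, a weak form of normality, or (relative) property (T). To my knowledge, non-uniqueness at $p_u$ was not known for any hyperbolic group without property (T), nor for any lattice in $\mathbb H^d$ with $d\ge3$.

Hutchcroft and Pan [HP1] introduced a stronger property. Let $\Gamma$ be a subgroup of a finitely generated group with Cayley graph $G$. A cluster is *$\Gamma$-infinite* if it contains infinitely many elements of $\Gamma$. Let $p_u(\Gamma;G)$ be the threshold for having a unique $\Gamma$-infinite cluster. The group $\Gamma$ is an *obstacle to uniqueness* if, for every such $G$, there is not a unique $\Gamma$-infinite cluster at $p_u(\Gamma;G)$.

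They conjecture [HP1, §1.2] that a finitely generated group that is not virtually cyclic is an obstacle if and only if its first $\ell^2$-Betti number $\beta_1^{(2)}$ vanishes.

### New results

Say that a finitely generated group *has no cut pair* if it has a Floyd boundary $Z$ (see §2) that is infinite and such that $Z\setminus F$ is connected whenever $|F|\le2$.

**Theorem A.** *A group with no cut pair is an obstacle to uniqueness. In particular, none of its Cayley graphs has a unique infinite cluster at $p_u$. This applies to:*

1. *every one-ended hyperbolic group that is not virtually a surface group and does not split over a two-ended subgroup;*
2. *every lattice, cocompact or not, in the isometry group of a negatively curved symmetric space of dimension at least $3$.*

In both cases $p_c<p_u$ [Hu, CS], so there are infinitely many infinite clusters at $p_u$. Together with the Kazhdan case, this settles the problem for all lattices in connected noncompact simple Lie groups with finite centre, except those locally isomorphic to $\mathrm{SL}_2(\mathbb R)$. The exception is necessary, by [BS01a].

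**Theorem B.**

*(a) Every non-elementary torsion-free hyperbolic group with $\beta_1^{(2)}=0$ is an obstacle to uniqueness.*

*(b) The fundamental group of a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary is an obstacle to uniqueness and has $\beta_1^{(2)}>0$. Hence the Hutchcroft–Pan conjecture is false.*

**Theorem C.** *Let $G$ be a Cayley graph of a non-elementary hyperbolic group, with volume growth rate $v$. Put*
$$\gamma(p)=\limsup_n\tfrac1n\log\mathbb E_p|K_o\cap B(o,n)|.$$

*(a) Almost surely, every infinite cluster $K$ satisfies $\limsup_n\frac1n\log|K\cap B(o,n)|=\gamma(p)$. The function $\gamma$ is left-continuous.*

*(b) We have $\gamma(p)=v$ if and only if there is a unique infinite cluster at $p$.*

*In particular, $\gamma$ jumps at $p_u$ for the hyperbolic groups in Theorems A and B.*

Previously, Lalley [La] proved that the dimension of the limit set is continuous at $p_u$ for certain planar tessellations. Hutchcroft and Pan [HP2] proved that it jumps for products of trees with amenable groups and for lamplighters on trees.

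Part (b) of Theorem C rests on a general fact. In the language of [AFH], it says that non-unique clusters have co-spectral radius less than one.

**Theorem D.** *Let $(X_n)$ be lazy simple random walk on a nonamenable Cayley graph. If there is not a unique infinite cluster at $p$, then $\mathbb E\,\tau_p(X_0,X_n)$ decays exponentially in $n$.*

### Method and credit

We use the Floyd metric, as in the work of Dussaule, Wang and Yang [DWY] on branching random walk. They study a random set through its limit set in the Floyd boundary. They work at *transition points*, from which the relevant directions are separated in the Floyd metric and the group behaves like a tree.

We study the *interfaces between clusters*. Uniqueness at $p_u$ would give arbitrarily sparse interfaces just below $p_u$. We tighten these by a variational argument. When there is no cut pair, a tight interface branches in the Floyd metric, and so it is uniformly nonamenable. This contradicts a principle discovered by Frączyk [Fr]: sparse factors of iid can be cut cheaply into finite pieces. We prove the version of his result that we need.

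The passage from rigidity of partitions to percolation follows [LS, GT]. Theorem C(a) uses a device of [DWY], the concatenation of long blocks.

### Percolation facts used

- **(F1)** For an infinite subgroup $H$, there is a.s. a unique $H$-infinite cluster if and only if $\inf_{g\in H}\tau_p(o,g)>0$. We then say that $H$ has *long-range order*. This is [LS] for the whole group and [HP1, Theorem 1.4] in general.
- **(F2)** Infinite clusters cannot be distinguished by translation-invariant measurable properties [LS].
- **(F3)** Almost surely, any two distinct infinite clusters are adjacent along only finitely many edges [Ti].

We also use the Harris inequality and the mass-transport principle.

## 2. Floyd geometry

Let $\Gamma$ have a finite symmetric generating set $S\not\ni o$, with word metric $d$. Write $|x|=d(o,x)$, $\Delta=|S|$ and $b_r=|B(o,r)|$.

Fix $\lambda\in(0,1)$. The *Floyd metric* $\delta_x$ is the path metric in which an edge at distance $k$ from $x$ has length $\lambda^k$. These metrics are pairwise bi-Lipschitz. Their common completion $\Gamma\sqcup Z$ is compact, and $\Gamma$ acts on it by homeomorphisms. The set $Z$ is the *Floyd boundary*. For $A\subset\Gamma$, let $\Lambda(A)=\overline A\cap Z$ be its set of limit points.

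We use Karlsson's estimate [Ka]. If a word geodesic $[y,z]$ is at distance at least $r$ from $x$, then
$$\delta_x(y,z)\le\psi(r):=2\sum_{j\ge0}\lambda^{\max(r,j/2)}.\tag{1}$$
Indeed, a point $j$ steps from the point of $[y,z]$ nearest to $x$ is at distance at least $\max(r,j/2)$ from $x$. Note that $\psi(r)\to0$ as $r\to\infty$.

Call $x\in\Gamma$ a *$(c,N)$-branch point* of $W\subset\Gamma$ if $W$ contains three sets of size $N$ at pairwise $\delta_x$-distance at least $c$. The next lemma is a Floyd version of the Benjamini–Schramm "magic lemma" [BS01b]; compare [Hu].

**Lemma 1.** *For each $c>0$ there is $C(c)$ such that every finite $W\subset\Gamma$ has at most $C(c)|W|/N$ $(c,N)$-branch points.*

*Proof.* Put $\mathrm{Sh}(x)=\{y\in\Gamma:\delta_x(o,y)\ge c/4\}$. Choose $k$ with $\psi(k)<c/8$. Then choose $D>k$ with $\psi(D/2)\le c/8$ and $\psi(D-k)\le c/16$. We claim that
$$|x'|\ge|x|\ \text{ and }\ d(x,x')\ge D\quad\Longrightarrow\quad\operatorname{diam}_{\delta_x}\mathrm{Sh}(x')\le c/4.\tag{2}$$

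Each $u\in[o,x]$ satisfies both $d(x',u)\ge d(u,x)$ and $d(x',u)\ge D-d(u,x)$. So $d(x',u)\ge D/2$, and (1) gives $\delta_{x'}(o,x)\le c/8$.

Let $y\in\mathrm{Sh}(x')$. Then $\delta_{x'}(x,y)\ge c/8$, so $[x,y]$ contains a vertex $u$ with $d(u,x')\le k$. The geodesics $[x',u]$ and $[u,y]\subset[x,y]$ are both at distance at least $D-k$ from $x$. Hence $\delta_x(x',y)\le c/8$, which proves (2).

Let $x_1,\dots,x_m$ be branch points at pairwise distance at least $D$, ordered so that $|x_1|\ge\dots\ge|x_m|$. It suffices to show that $m\le|W|/N$, since we can then take $C(c)=b_D$. Of the three sets belonging to $x_i$, at least two lie in $\{y:\delta_{x_i}(o,y)\ge c/2\}$. Call them $Y_i$ and $Y_i'$.

Start with the partition of $W$ into singletons. At step $i$, merge all blocks that meet $Y_i\cup Y_i'$. We show by induction that the block created at step $i$ lies in $\mathrm{Sh}(x_i)$. By the induction hypothesis and (2), every block present before step $i$ has $\delta_{x_i}$-diameter at most $c/4$. This gives the induction step. It also shows that none of these blocks meets both $Y_i$ and $Y_i'$.

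Therefore the sum of $\min(|Q|,N)$ over all blocks $Q$ drops by at least $N$ at each step. It starts at $|W|$, so $m\le|W|/N$. ∎

## 3. Tight interfaces are nonamenable

In this section $\Gamma$ has no cut pair. Since $Z$ is infinite, $\Gamma$ contains a nonabelian free subgroup [Ka]. So there is $h>0$ such that $|\partial F|\ge h|F|$ for all finite $F\subset\Gamma$, where $\partial F$ is the edge boundary.

Call $A\subset\Gamma$ *expanding* if, for every finite $F\subset A$, at least a quarter of the edges of $\partial F$ lead into $A\setminus F$. Call $A$ *tight* if both $A$ and $A^c$ are expanding. Tight sets form a closed, translation-invariant subset of $\{0,1\}^\Gamma$.

If $A$ is expanding and $f:A\to[0,\infty)$ has finite support, then integrating over level sets gives
$$\frac h4\sum_{a\in A}f(a)\le\sum_{\text{edges }\{x,y\}\subset A}|f(x)-f(y)|.\tag{3}$$

**Lemma 2.** *There is $R_0\ge1$ such that every expanding set containing a ball of radius $R_0$ has at least three limit points.*

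*Proof.* Fix $q\ge2$ with $\Delta\lambda^q<1$. Applying (3) to $f^q$ and using Hölder's inequality gives
$$\sum_Af^q\le C\sum_{\text{edges }\{x,y\}\subset A}|f(x)-f(y)|^q.$$
If $f$ is $1$-Lipschitz for $\delta_o$, the right side is at most $C_1:=C\sum_{k\ge0}\Delta^{k+1}\lambda^{qk}<\infty$. This constant does not depend on $A$.

Fix $t>0$ and three points $\zeta_1,\zeta_2,\zeta_3\in Z$ at pairwise $\delta_o$-distance at least $6t$. Choose $R_0$ so that, for each $i$, the ball $B(o,R_0)$ contains more than $C_1t^{-q}$ vertices within $\delta_o$-distance $t$ of $\zeta_i$.

Suppose the lemma fails. After translating, there is an expanding $A\supset B(o,R_0)$ with $\Lambda(A)$ contained in a two-point set $L\subset Z$. By compactness, $f=(\delta_o(\cdot,L)-t)_+$ has finite support on $A$. Some $\zeta_i$ is at distance at least $3t$ from $L$, so $f\ge t$ within distance $t$ of $\zeta_i$. Hence $\sum_Af^q>C_1$, a contradiction. ∎

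Define the *collar* of $A$ by
$$T(A)=\{x: B(x,R_0)\text{ meets both }A\text{ and }A^c\}.$$

**Lemma 3.** *If $A$ is tight and each of $A$ and $A^c$ contains a ball of radius $R_0$, then $T(A)$ has at least three limit points.*

*Proof.* The closed sets $\Lambda(A)$ and $\Lambda(A^c)$ cover $Z$. Their intersection lies in $\Lambda(T(A))$. Indeed, if $a_n\in A$ and $a_n'\in A^c$ both tend to $\xi$, they are joined by paths whose $\delta_o$-length tends to $0$, and each such path meets $T(A)$.

Suppose $|\Lambda(T(A))|\le2$. Then $\Lambda(A)$ and $\Lambda(A^c)$ partition $Z\setminus\Lambda(T(A))$ into two relatively closed sets. Both are nonempty by Lemma 2. This contradicts the absence of a cut pair. ∎

**Proposition 4.** *There is $R$ with the following property. If $A$ is tight and $W\subset T(A)$ is finite, then at least half of the points of $W$ are within distance $R$ of $T(A)\setminus W$.*

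*Proof.* We first define two kinds of exceptional points of $W$.

Choose integers $N_j$ with $C(1/j)/N_j\le2^{-j-2}$. A point is exceptional of the first kind if it is a $(1/j,N_j)$-branch point of $W$ for some $j\ge1$. By Lemma 1, there are at most $|W|/4$ such points.

Let $r>R_0$. The function $f(a)=\min\{d(a,A\setminus W),\,r-R_0\}$ on $A$ is $1$-Lipschitz and vanishes off $W$. By (3), $\sum f\le4\Delta|W|/h$. If $x\in W$ satisfies $B(x,r)\cap A\subset W$, then some $a\in A\cap B(x,R_0)$ has $f(a)=r-R_0$. So the number of such $x$ is at most
$$\frac{4\Delta b_{R_0}}{h(r-R_0)}\,|W|.$$
Fix $r$ so that this is at most $|W|/8$. The same bound holds for $A^c$. A point $x\in W$ is exceptional of the second kind if $W$ contains $B(x,r)\cap A$ or $B(x,r)\cap A^c$. There are at most $|W|/4$ such points.

Next we choose $R$. Let $\mathcal X$ be the compact set of tight sets $A'$ such that $A'$ and its complement each contain a ball of radius $R_0$ centred in $B(o,r)$. By Lemma 3, for each $A'\in\mathcal X$ there are $j$ and $R$ such that $o$ is a $(1/j,N_j)$-branch point of $T(A')\cap B(o,R)$. For fixed $j$ and $R$ this is an open condition on $A'$, and it persists when $R$ increases. By compactness, a single $R\ge r$ works for all $A'\in\mathcal X$, with $j$ depending on $A'$.

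Now let $x\in W$ be non-exceptional, and suppose that $B(x,R)\cap T(A)\subset W$. The ball $B(x,r)$ contains a point $a\in A\setminus W$. Then $a\notin T(A)$, so $B(a,R_0)\subset A$. The same holds for $A^c$, and hence $x^{-1}A\in\mathcal X$. So, for some $j$, $x$ is a $(1/j,N_j)$-branch point of $T(A)\cap B(x,R)\subset W$. This makes $x$ exceptional, a contradiction. ∎

## 4. Sparse factors of iid

Let $I=\Gamma\times\mathbb N$, and let $(\beta_i)_{i\in I}$ be independent uniform signs. A *factor* is a measurable $\Gamma$-equivariant function of these signs. The *density* of a factor subset $U\subset\Gamma$ is $\mathbb P(o\in U)$.

The next proposition is a variant of Frączyk's theorem [Fr]. Its proof is an $\ell^2$ form of his entropy argument.

**Proposition 5.** *For each $\eta\in(0,1)$ there is $\varepsilon_0>0$ with the following property. Let $U$ be a factor subset of density $\varepsilon\in(0,\varepsilon_0]$. Then, using additional iid labels, $U$ can be equivariantly partitioned into finite pieces so that for all $x,y\in\Gamma$,*
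$$\mathbb P(x,y\in U\text{ lie in different pieces})\le\eta\varepsilon .$$

*Proof.* We may assume that each event $E_x=\{x\in U\}$ depends on finitely many signs. To see this, choose a factor $U'$ of that form with $\mathbb P(o\in U\triangle U')\le\eta\varepsilon/4$. Partition $U'$ with parameter $\eta/4$, restrict the partition to $U$, and make each point of $U\setminus U'$ a singleton.

Order $I$ using independent uniform marks, and condition on this order $\prec$. Let $E$ be a nonempty event depending on finitely many signs. On $E$, define the finitely supported vector
$$V^E_i=\mathbb E[\beta_i\mid E,\ (\beta_j)_{j\prec i}],\qquad i\in I.$$
Unmarked norms below are $\ell^2$ norms.

*Step 1: the vectors of different points are close.* Let $E'\subset E$ be two such events. The relative entropy of $\mathbb P(\cdot\mid E')$ with respect to $\mathbb P(\cdot\mid E)$ is $\log(\mathbb P(E)/\mathbb P(E'))$. The chain rule and Pinsker's inequality give
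$$\mathbb E\big[\|V^{E'}-V^E\|^2\,\big|\,E'\big]\le2\log\frac{\mathbb P(E)}{\mathbb P(E')}.\tag{4}$$
Write $V^x=V^{E_x}$ and take $E'=E_x\cap E_y$, which we may assume is nonempty. Since $2s\log(1/s)\le1$ on $(0,1]$, we get $\mathbb E[\|V^{E'}-V^x\|^2;E']\le\varepsilon$. The same holds for $y$. Thus
$$\mathbb E\big[\|V^x-V^y\|^2;\,E_x\cap E_y\big]\le4\varepsilon.\tag{5}$$

*Step 2: the vectors are long.* Put $L=\log(1/\varepsilon)$. On $E_x$ we have $\prod_i(1+\beta_iV_i^x)=1/\varepsilon$. Therefore
$$L\le\sum_i\beta_iV_i^x=\|V^x\|^2+M,\qquad M=\sum_i(\beta_i-V_i^x)V_i^x.$$
Under $\mathbb P(\cdot\mid E_x)$, the terms of $M$ are martingale differences. Taking $E$ to be the whole space in (4) gives
$$\mathbb E[M^2\mid E_x]\le\mathbb E[\|V^x\|^2\mid E_x]\le2L.$$
By Chebyshev's inequality,
$$\mathbb P\big(\|V^x\|^2<L/2\,\big|\,E_x\big)\le8/L.\tag{6}$$

*Step 3: the partition.* For $x\in U$, define a probability measure on $I$ by $m_x(i)=(V_i^x)^2/\|V^x\|^2$. Here $V^x\ne0$ because $\varepsilon<1$. Cauchy–Schwarz gives $\|m_x-m_y\|_1\le4\|V^x-V^y\|/\|V^x\|$. So (5) and (6) yield
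$$\mathbb E\big[\|m_x-m_y\|_1;\,E_x\cap E_y\big]\le\big(16/L+8\sqrt{2/L}\big)\varepsilon.\tag{7}$$

Take iid exponential variables $(\theta_i)_{i\in I}$, and let $c(x)$ be the index that minimizes $\theta_i/m_x(i)$. Given the signs and the order, and for $i$ in both supports,
$$\mathbb P\big(c(x)=c(y)=i\big)=\Big(\sum_j\max\Big\{\frac{m_x(j)}{m_x(i)},\frac{m_y(j)}{m_y(i)}\Big\}\Big)^{-1}\ge\frac{\min\{m_x(i),m_y(i)\}}{\sum_j\max\{m_x(j),m_y(j)\}}.$$
Summing over $i$ shows that $c(x)\neq c(y)$ has conditional probability at most $\|m_x-m_y\|_1$.

Partition $U$ into the fibres of $c$. They are finite, because each sign influences only finitely many of the events $E_x$. By (7), the required bound holds once $\varepsilon_0$ is small. ∎

## 5. Rigidity of partitions, and proof of Theorem A

**Theorem 6.** *Let $\Gamma$ have no cut pair. There is $\varepsilon_1>0$ with the following property. Let $\mathcal P$ be a factor partition of $\Gamma$ in which any two neighbours lie in different classes with probability at most $\varepsilon_1$. Then some factor subset is almost surely a class of $\mathcal P$.*

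In particular, the Bernoulli orbit equivalence relation of $\Gamma$ is non-approximable in the sense of [GT].

*Proof.* A *labelling* is a factor map $\sigma:\Gamma\to\mathcal P\cup\{*\}$. Equivariance means that $\sigma_{g\beta}(gx)=g\,\sigma_\beta(x)$, where $g*=*$. Modulo null sets, labellings form a complete metric space under
$$\operatorname{dist}(\sigma,\sigma')=\mathbb P(\sigma(o)\ne\sigma'(o)).$$

Give an edge cost $0$ if its two labels agree, cost $1$ if exactly one label is $*$, and cost $2$ otherwise. Let $\mathcal E(\sigma)$ be half the expected total cost of the edges at $o$. This function is continuous. The labelling $\sigma_0$ that sends each vertex to its own class has $\mathcal E(\sigma_0)\le\Delta\varepsilon_1$.

By Ekeland's variational principle [Ek], there is a labelling $\sigma$ such that
$$\mathcal E(\sigma)+\tfrac h8\operatorname{dist}(\sigma,\sigma_0)\le\Delta\varepsilon_1\tag{8}$$
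and
$$\mathcal E(\sigma')\ge\mathcal E(\sigma)-\tfrac h8\operatorname{dist}(\sigma,\sigma')\quad\text{for every labelling }\sigma'.\tag{9}$$
For $K\in\mathcal P$, let $A_K=\sigma^{-1}(K)$.

*Step 1: almost surely every $A_K$ is tight.* Otherwise there is a fixed finite nonempty $F$ for which one of the following has positive probability.

- For some $K$, we have $F\subset A_K$ and fewer than a quarter of the edges of $\partial F$ lead into $A_K$. Relabelling $F$ by $*$ lowers the total cost by at least $(\frac34-\frac14)|\partial F|$.
- For some $K$, we have $F\subset A_K^c$ and more than three quarters of the edges of $\partial F$ lead into $A_K$. Relabelling $F$ by $K$ lowers the total cost by at least $(\frac34-2\cdot\frac14)|\partial F|$.

In either case the gain is at least $h|F|/4$.

The shift action is essentially free. Hence there is a factor set, of some density $\alpha>0$, consisting of points $x$ for which the sets $xF$ admit this relabelling and are at pairwise distance at least $2$. Relabel all these sets to obtain $\sigma'$. Then $\operatorname{dist}(\sigma,\sigma')\le\alpha|F|$, while mass transport gives $\mathcal E(\sigma')\le\mathcal E(\sigma)-\alpha h|F|/4$. This contradicts (9).

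*Step 2: almost surely $\sigma$ is constant.* Put $b=b_{R_0}$ and
$$U=\{x:\sigma\text{ is not constant on }B(x,R_0)\}=\bigcup_KT(A_K).$$
The sets $A_K$ are disjoint, so each vertex lies in at most $b$ collars. The density $\varepsilon$ of $U$ is at most $2b\,\mathcal E(\sigma)\le2b\Delta\varepsilon_1$.

Suppose $\varepsilon>0$. Take $R$ from Proposition 4 and set $\eta=1/(4bb_R)$. If $\varepsilon_1$ is small enough, Proposition 5 partitions $U$ into finite pieces with this parameter. Call $x\in U$ *exposed* if $B(x,R)$ meets a piece other than its own. Then
$$\mathbb P(o\text{ is exposed})\le b_R\eta\varepsilon=\frac{\varepsilon}{4b}.$$

Let $Q$ be a piece. By Step 1 and Proposition 4, at least half of the points of $Q\cap T(A_K)$ are exposed, for each $K$. Summing over $K$ shows that at least $|Q|/(2b)$ points of $Q$ are exposed. Mass transport then gives $\mathbb P(o\text{ is exposed})\ge\varepsilon/(2b)$, a contradiction. So $U$ is almost surely empty.

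*Step 3.* If $\varepsilon_1<h/(8\Delta)$, then (8) shows that $\sigma(o)\ne*$ with positive probability. By ergodicity, the constant value of $\sigma$ is almost surely a class of $\mathcal P$. This class is a factor subset. ∎

### Proof of Theorem A

Let $G$ be a Cayley graph of a finitely generated group containing $\Gamma$. The standard coupling of all percolation parameters uses iid uniform edge labels. These labels can be realized as a factor. Indeed, $\Gamma$ acts freely on oriented edges with countably many orbits, so we can label the oriented edges and add the two labels of each edge modulo $1$.

Suppose that at $p$ there is a unique $\Gamma$-infinite cluster $K$. Necessarily $p>0$. Enumerate $\Gamma$. For $x\in\Gamma$, put $\varphi(x)=xg$, where $g$ is the first element with $xg\in K$.

For $q<p$, let $\mathcal P_q$ be the factor partition in which $x$ and $y$ are equivalent when $\varphi(x)$ and $\varphi(y)$ are joined by a $q$-open path. Almost surely, every finite $p$-open path is $q$-open for some $q<p$. So $\mathcal P_q$ satisfies the hypothesis of Theorem 6 when $q$ is close enough to $p$.

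Let $C$ be the image under $\varphi$ of the class given by Theorem 6. It is a nonempty factor subset of $\Gamma$, and it lies in a single $q$-cluster. Since the shift is mixing,
$$\tau_q(o,g)\ge\mathbb P(o,g\in C)\longrightarrow\mathbb P(o\in C)^2>0\qquad\text{as }g\to\infty\text{ in }\Gamma.\tag{10}$$
By (F1), there is a unique $\Gamma$-infinite cluster at $q$. Hence $p>p_u(\Gamma;G)$, and $\Gamma$ is an obstacle.

It remains to check the two families of examples. We use the following result [Ge; GP, Theorem A]. For a relatively hyperbolic group and $\lambda$ close to $1$, there is a continuous equivariant surjection from $Z$ onto the Bowditch boundary. The fibre over a conical point is a single point, and the fibre over a parabolic point with stabilizer $P$ is $\Lambda(P)$.

In case 1, $Z$ is therefore the Gromov boundary. It is a continuum without local cut points [Bo], so no finite set disconnects it.

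In case 2, the Bowditch boundary is a sphere of dimension at least $2$. It suffices to show that $\Lambda(P)$ is a single point for each cusp group $P$. Such a group is undistorted and virtually nilpotent. It is one-ended, since it acts properly and cocompactly on a horosphere homeomorphic to $\mathbb R^m$ with $m\ge2$.

Replace each edge of a Cayley graph of $P$ by a path of bounded length in $\Gamma$. By polynomial growth and undistortedness, the sum of the $\delta_o$-lengths of all these paths is finite. By one-endedness, any two sufficiently remote elements of $P$ are joined by a simple path in $P$ avoiding any prescribed finite set. So their $\delta_o$-distance tends to $0$, as required. ∎

## 6. Proof of Theorem B

**(b)** Let $M$ be such a manifold. The group $\pi_1M$ is hyperbolic, and its boundary is a Sierpiński carpet. So Theorem A applies. Also, $M$ is aspherical and homotopy equivalent to a $2$-complex. Hence
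$$\beta_2^{(2)}-\beta_1^{(2)}=\chi(M)=\tfrac12\chi(\partial M)<0.$$

**(a)** We use strong accessibility [LT]. Start with a torsion-free hyperbolic group and repeatedly pass to the vertex groups of the Grushko or cyclic JSJ decomposition. All groups that occur are hyperbolic. The process ends after finitely many steps, in groups that are free, closed surface groups, or one-ended with no splitting over $\mathbb Z$. We induct on the length of this hierarchy.

Let $\Gamma$ be non-elementary with $\beta_1^{(2)}(\Gamma)=0$. Then $\Gamma$ is one-ended and is not virtually a surface group. If it is terminal, Theorem A applies.

Otherwise $\Gamma$ is the fundamental group of a finite graph of groups with infinite cyclic edge groups. All $\ell^2$-Betti numbers of $\mathbb Z$ vanish, so by Mayer–Vietoris $\beta_1^{(2)}(\Gamma)$ is the sum of the $\beta_1^{(2)}$ of the vertex groups. By induction, each vertex group is cyclic or an obstacle. They are not all cyclic, since $\Gamma$ would then commensurate an infinite cyclic subgroup and be elementary.

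Suppose $\Gamma$ has long-range order at $p$ in some Cayley graph $G$. By (F1), it suffices to find $q<p$ at which $\Gamma$ has long-range order. The non-cyclic vertex groups are obstacles, so they all have long-range order at some $q<p$. By the Harris inequality, long-range order passes to conjugates and to finite-index overgroups. It clearly passes to infinite subgroups. So it holds at $q$ for every vertex and edge stabilizer of the Bass–Serre tree.

Work at parameter $q$. Each vertex stabilizer has a unique cluster meeting it infinitely often. For adjacent vertices these clusters coincide, because some cluster meets the edge stabilizer infinitely often. So they all equal one cluster $C$.

Fix a vertex stabilizer $H$ and an element $g\in\Gamma$. Since $\mathbb P(g^{-1}\in C)>0$, ergodicity under $H$ shows that $C\cap Hg^{-1}$ is almost surely infinite. Hence
$$\mathbb P(g\in C)=\mathbb P(|K_g\cap gHg^{-1}|=\infty)=\mathbb P(|K_o\cap Hg^{-1}|=\infty)\ge\mathbb P(o\in C).$$
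These events are increasing, so $\tau_q(o,g)\ge\mathbb P(o\in C)^2>0$ for all $g\in\Gamma$. ∎

## 7. Proof of Theorem D

Let $G$ be a Cayley graph of a nonamenable group $\Gamma$, and let $0<p<1$.

**Lemma 7.** *Almost surely, for all distinct clusters $K,K'$ and all $k$, only finitely many vertices of $K$ are at distance $k$ from $K'$.*

*Proof.* For $k=1$ this follows from (F3). Let $k\ge2$. Condition on $K'=K_x$, and take $y\notin K'$. The edges with both ends outside $K'$ are still iid. For each vertex $z$ at distance $k$ from $K'$, mark one edge from $z$ to a vertex at distance $k-1$.

Explore $K_y$ one edge at a time. Each marked edge that is examined is open with conditional probability $p$. So if $K_y$ has infinitely many vertices at distance $k$ from $K'$, it almost surely has infinitely many at distance $k-1$. The lemma follows by induction. ∎

Let $\mathcal Y$ be the space of pairs $(\omega,K)$, where $\omega$ is a configuration and $K$ is one of its clusters. Equip it with $\mathbb P_p$ in the first coordinate and counting measure in the second. The diagonal action of $\Gamma$ preserves this measure, and so defines a unitary representation $\pi$ on $L^2(\mathcal Y)$. The unit vector $\xi=\mathbf 1\{o\in K\}$ satisfies
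$$\langle\pi(g)\xi,\xi\rangle=\tau_p(o,g).$$

For finitely supported $\nu$, write $\pi(\nu)=\sum_g\nu(g)\pi(g)$. Let $\mu$ be the step distribution of the lazy walk. Theorem D follows from the next proposition.

**Proposition 8.** *If there is not a unique infinite cluster, then $\|\pi(\mu)\|<1$.*

*Proof.* For $0\le m\in L^1(\mathcal Y)$, define the random variables
$$|m|=\sum_Km(\omega,K),\qquad J(m)=|m|-\max_Km(\omega,K).$$
For $K\neq K'$, let $u_{K,K'}$ be the uniform measure on the vertices of $K$ closest to $K'$. This set is finite by Lemma 7. With the convention $0/0=0$, define
$$\phi_m=\mathbb E\sum_{K\ne K'}\frac{m(\omega,K)\,m(\omega,K')}{|m|}\,u_{K,K'}\ \in\ \ell^1(\Gamma).$$

We have $\|\phi_m\|_1\ge\mathbb EJ(m)$, and the map $m\mapsto\phi_m$ is equivariant. It is $3$-Lipschitz, because $a\mapsto a\otimes a/\|a\|_1$ is $3$-Lipschitz on nonnegative $\ell^1$ vectors. Nonamenability gives $\|\phi\|_1\le C\sum_{s\in S}\|\phi-s\phi\|_1$ for all $\phi\in\ell^1(\Gamma)$. Therefore
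$$\mathbb EJ(m)\le3C\sum_{s\in S}\|m-sm\|_{L^1(\mathcal Y)}.\tag{11}$$

Suppose $\|\pi(\mu)\|=1$. Then $\pi$ has almost invariant unit vectors $\xi_n$, and the functions $m_n(\omega,K)=|\xi_n(\omega,K)|^2$ are almost invariant in $L^1(\mathcal Y)$. The functions $|m_n|^{1/2}$ are almost invariant unit vectors in $L^2(\mathbb P_p)$.

The mean-zero part of $L^2(\mathbb P_p)$ has no almost invariant vectors, since the nonamenable group $\Gamma$ permutes its Fourier–Walsh basis with finite stabilizers. Hence $|m_n|\to1$ in $L^1(\mathbb P_p)$.

By considering the cluster that maximizes $m_n+m_k$, we obtain the pointwise bound
$$\sum_K|m_n(\omega,K)-m_k(\omega,K)|\le\big||m_n|-|m_k|\big|+2J(m_n+m_k).$$
Applying (11) to $m_n+m_k$ shows that $(m_n)$ is Cauchy in $L^1(\mathcal Y)$. Its limit $m$ is invariant, with $|m|=1$ and $J(m)=0$. So $m$ selects one cluster equivariantly. As in (10), this gives long-range order, and (F1) gives uniqueness. ∎

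## 8. Proof of Theorem C

Let $\Gamma$ be non-elementary hyperbolic. Write $(x|y)$ for the Gromov product at $o$, and choose $\kappa$ so that $(x|z)\ge\min\{(x|y),(y|z)\}-\kappa$ for all $x,y,z$. Let $S_n$ be the sphere of radius $n$, and put $H_n(p)=\sum_{x\in S_n}\tau_p(o,x)$. We may assume $p>0$.

We use the bound $b_n\le Ce^{vn}$ [Co] and the extension lemma [DWY, §2.2]. The latter gives constants $c,l$ such that, for all $g,g'\in\Gamma$, there is $f$ with
$$|f|\le l\quad\text{and}\quad|gfg'|\ge|g|+|g'|-c.\tag{12}$$

### Part (a)

For $Y\subset\Gamma$, the finite words in the alphabet $Y$ form a rooted tree, with metric $d_T$. Write $\bar w\in\Gamma$ for the product of the letters of a word $w$.

**Lemma 9.** *There are $c_0>0$ and $n_0$ with the following property. For $n\ge n_0$ and any nonnegative weights on $S_n$, there are $X\subset S_n$, carrying at least a fraction $c_0$ of the weight, and $f$ with $|f|\le l$, such that words in $Y=fX$ satisfy*
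$$d(\bar w,\bar w')\ge d_T(w,w')-2n.$$

*Proof.* Put $c_1=(l+c)/2+2\kappa$. Fix integers $k>c_1+l$ and $D>4l+2c_1+6\kappa$. Choose a geodesic word for each element of $S_n$. By pigeonhole, there is a $D$-separated set $X$ that carries a fixed fraction of the weight and whose words share their first $k$ and last $k$ letters.

Pick $x_0\in X$, and apply (12) to $(x_0,x_0)$ to get $f$. Then $(x_0^{-1}|fx_0)\le(l+c)/2$. For $y,y'\in Y$, both $(x_0^{-1}|y^{-1})$ and $(y'|fx_0)$ are at least $k-l>c_1$. Hyperbolicity now gives $(y^{-1}|y')\le c_1$.

For large $n$, we claim that $(y^{-1}|\bar w)\le c_1+\kappa$ for all $y\in Y$ and all words $w$. This is clear for the empty word. If it holds for $w$, then for $y'\in Y$,
$$(y'|y'\bar w)=|y'|-(y'^{-1}|\bar w)\ge n-l-c_1-\kappa.\tag{13}$$
Together with $(y^{-1}|y')\le c_1$, this gives the claim for $y'w$. It follows that $|y\bar w|\ge|\bar w|+1$ when $n$ is large.

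Suppose $w,w'$ have different first letters $y,y'$. Then $(y|y')\le n+l-D/2$. By (13) and hyperbolicity, $(\bar w|\bar w')\le n+l-D/2+2\kappa\le n$. This proves the lemma for words with no common prefix. The general case follows by cancelling the common prefix. ∎

By Markov's inequality and Borel–Cantelli, every cluster almost surely has upper growth rate at most $\gamma(p)$. For $n\ge n_0$, put
$$\alpha_n(p)=\frac{\log\big(\frac12c_0p^lH_n(p)\big)}{n+l}.$$
We claim that if $\alpha_n(p)>0$, then $K_o$ has upper growth rate at least $\alpha_n(p)$ with positive probability. The proof is a weighted second-moment argument as in [Ly].

Apply Lemma 9 with the weights $\tau_p(o,x)$. Call the tree edge $(w,wy)$ *good* if $\bar w$ and $\bar wy$ are joined by an open path inside $B(\bar w,r)$. Its probability $t_y$ depends only on $y$. By the Harris inequality, for large $r$ all $t_y$ are positive and
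$$M:=\sum_{y\in Y}t_y\ge\tfrac12c_0p^lH_n(p)>1.$$

Let $E_w$ be the event that all edges from the root to $w$ are good. Let $t_w$ be the product of $t_y$ over the letters of $w$, so that $t_w\le\mathbb P(E_w)$.

Suppose $w,w'$ have last common ancestor $u$. Let $E'$ be the event that all edges on the path from $u$ to $w'$, other than the first $2r+2n+1$, are good. By Lemma 9, $E'$ is independent of $E_w$. By the Harris inequality, $\mathbb P(E_{w'})\ge t_u\mathbb P(E')/C$, with $C$ independent of $w$ and $w'$. Thus
$$\mathbb P(E_w\cap E_{w'})\le C\,\mathbb P(E_w)\,\mathbb P(E_{w'})/t_u.$$

Summing over words of length $j$, define
$$W_j=M^{-j}\sum_w\frac{t_w}{\mathbb P(E_w)}\mathbf 1_{E_w}.$$
Then $\mathbb EW_j=1$ and $\mathbb EW_j^2\le C\sum_{i\ge0}M^{-i}$. By the Paley–Zygmund inequality, with positive probability $W_j\ge1/2$ for infinitely many $j$. For such $j$, at least $M^j/2$ words of length $j$ have $\bar w\in K_o\cap B(o,j(n+l))$. The map $w\mapsto\bar w$ has bounded fibres by Lemma 9, so the claim follows.

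The claim and the upper bound give $\alpha_n(p)\le\gamma(p)$. By definition, $\gamma(p)=\max\{0,\limsup_n\alpha_n(p)\}$. Hence
$$\gamma(p)=\max\Big\{0,\ \sup_{n\ge n_0}\alpha_n(p)\Big\}.$$
By (F2) and ergodicity, all infinite clusters have the same deterministic upper growth rate. It must therefore equal $\gamma(p)$.

Each $H_n$ is an increasing limit of polynomials in $p$, so the last formula shows that $\gamma$ is lower semicontinuous. Since $\gamma$ is nondecreasing, it is left-continuous.

### Part (b)

If the infinite cluster is unique, then long-range order gives $\gamma(p)=v$.

Suppose there is not a unique infinite cluster. Then $\rho:=\|\pi(\mu)\|<1$ by Proposition 8. We convert this spectral gap into a growth gap. For subgroups, the analogous result is due to Coulon, Dal'Bo and Sambusetti [CDS]. Since $\pi$ preserves nonnegative functions, $0\le\nu\le\nu'$ implies $\|\pi(\nu)\|\le\|\pi(\nu')\|$.

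By Cannon's theorem [Ca], there is a finite directed graph, with edges labelled by $S$, whose paths from an initial state spell geodesic words and correspond bijectively to the elements of $\Gamma$. We may assume that every state is reachable. Let $\mathsf A$ be its adjacency matrix. Its spectral radius is at most $e^v$.

Let $P_n(a,b)\subset S_n$ be the set of elements spelled by paths of length $n$ from state $a$ to state $b$. Put $\mathsf N_n(a,b)=\|\pi(\mathbf 1_{P_n(a,b)})\|$. Entrywise,
$$\mathsf N_{n+m}\le\mathsf N_n\mathsf N_m,\qquad\mathsf N_n\le\mathsf A^n.$$

We have $H_n(p)\le\|\pi(\mathbf 1_{S_n})\|$, and a path visits boundedly many strongly connected components. So it suffices to show that $\limsup_n\mathsf N_n(a,b)^{1/n}<e^v$ whenever $a$ and $b$ lie in the same component. This is clear if that component has spectral radius less than $e^v$.

Fix a component of spectral radius $e^v$ and a state $a$ in it. Put $L_n=P_n(a,a)$. By Perron–Frobenius, there is $c'>0$ with $|L_n|\ge c'e^{vn}$ for infinitely many $n$. The following fact comes from [AL, GMM], and we include a proof.

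**Claim.** *There is a finite set $B$ such that $\Gamma=\bigcup_nBL_nB$.*

Fix $w\in\Gamma$, and take a large $n$ with $|L_n|\ge c'e^{vn}$. For $g\in L_n$ and $0\le i\le n$, cut the word of $g$ as $g_1g_2$ with $|g_1|=i$. Applying (12) twice gives an element
$$g^{(i)}=g_1fwf'g_2,\qquad|g^{(i)}|\ge n+|w|-2c.$$
The path spelled by this product is at most $2c+2l$ longer than a geodesic. By hyperbolicity, two such paths with the same endpoints stay synchronously within a distance $k$ that does not depend on $w$ or $n$. In particular, for fixed $i$ the map $g\mapsto g^{(i)}$ has uniformly bounded fibres.

There are $(n+1)|L_n|$ pairs $(g,i)$, and at most $b_{n+|w|+2l}\le C_w|L_n|$ values. So for large $n$ there are two pairs $(g,i)$ and $(g',i')$ with the same value and with $i'\ge i+|w|+l$. The copy of $w$ in the first path then runs alongside a subword $u$ of $g'$. Hence $w\in B(o,k)\,u\,B(o,k)$. The path spelling $u$ extends to a loop at $a$ by adding paths of bounded length at both ends. This proves the claim.

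By the claim, the support of $\mu^{*j}$ is covered by at most $Cj$ sets of the form $xL_ny$ with $x,y\in B$. The restriction $\nu$ of $\mu^{*j}$ to one of them has mass $\|\nu\|_1\ge1/(Cj)$. For large $j$, we get $\|\pi(\nu)\|\le\rho^j<\|\nu\|_1$. Since $\nu\le\mathbf 1_{xL_ny}$, this $n$ satisfies
$$\mathsf N_n(a,a)\le\|\pi(\nu)\|+|L_n|-\|\nu\|_1<|L_n|=\mathsf A^n(a,a).$$

Restrict $\mathsf N_n$ and $\mathsf A^n$ to the irreducible block of $\mathsf A^n$ containing $a$. By strict monotonicity of the Perron eigenvalue, the restriction of $\mathsf N_n$ has spectral radius less than $e^{vn}$. Hence
$$\limsup_j\mathsf N_{jn}(a,a)^{1/(jn)}<e^v.$$

Finally, every path in the component extends to a loop at $a$ whose length is divisible by $n$. The added paths can be taken of bounded length, depending only on the endpoints and the length of the original path. By positivity of $\pi$, the same strict bound therefore holds for all pairs of states in the component and all lengths. This proves $\gamma(p)<v$. ∎
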